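\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,float}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathop{\mathbf{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\bsigma}{\boldsymbol{\sigma}}
\newcommand{\bphi}{\boldsymbol{\phi}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\sfL}{\mathsf{L}}
\newcommand{\sfK}{\mathsf{K}}
\newcommand{\sfk}{\mathsf{k}}
\newcommand{\sfs}{\mathsf{s}}
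\newcommand{\sfp}{\mathsf{p}}
\newcommand{\sft}{\mathsf{t}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\polylog}{\mathrm{polylog}}

\title{Comparison Sketching:\\ Near Neighbors with Approximation $3+\eps$ in Every Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give data structures for high-dimensional near neighbor search whose approximation depends on neither the dimension nor the norm. They use $O(dn^{1+\eps})$ space and preprocessing time, and answer queries one at a time.
\begin{itemize}
\item For $\ell_\infty^d$, we obtain approximation $3$ with query time $d^2\cdot n^{1-\Omega(1/\log\log n)}$. The same bound holds with approximation $3+\eps$ for every $\ell_p$, uniformly in $p$. For this approximation and space, Indyk's data structure has exponent $1-\Theta(1/\log d)$, and any approximation below $3$ would solve partial match.
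\item For \emph{every} norm on $\R^d$ with $d\ge\log n$, we obtain approximation $3+\eps$ with query time $d^2\cdot n^{1-1/\polylog(d)}$. This beats a linear scan by any desired polynomial in $d$ once $n$ is quasi-polynomial in $d$. Earlier high-dimensional data structures for general norms have approximation $\Omega(\log d)$.
\end{itemize}
The savings fall just short of a fixed power of $n$. Our data structures do not partition the space. The query defines a tournament on the dataset, the resolvent of this tournament turns the near neighbor into an outlying inner product, and a polynomial identity lets us evaluate each of many long inner products with few table lookups.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about approximate near neighbor search in high-dimensional normed spaces. A dataset $P\subset\R^d$ of $n$ points is preprocessed so that, given a query $q$ within distance $r$ of $P$, one can quickly find a point of $P$ within distance $cr$ of $q$. For $\ell_1$ and $\ell_2$, every constant $c>1$ admits sublinear query time and polynomial space~\cite{HIM12}.

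For other norms, the known approximations grow with the complexity of the norm. They are $O(\log p)$ for $\ell_p$~\cite{AN25}, $O(\log\log d)$ for $\ell_\infty$~\cite{I01}, and $O(\log d)$ for general norms in the cell-probe model~\cite{ANNRW18a}. One can sometimes insist on a constant approximation and pay in space. Bao, Baweja, Menand, Waingarten, White and Zhang~\cite{BBMWWZ24} introduced average-distortion sketching, and used it to obtain any large constant approximation $c$ for $\ell_p$ in $n^{O(p/c)}$ space. Indyk~\cite{I01} obtained approximation $3$ for $\ell_\infty$ in $n^{O(\log d)}$ space. These data structures compress the query to a short message and store an answer for each message. They are thus decision trees, a model in which a constant approximation for $\ell_\infty$ is provably expensive~\cite{ACP08}. This leads to the following question:
\begin{quote}
Can one use sketches which are too long to index a table, and thereby search any normed space with a constant approximation in near-linear space?
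\end{quote}
We show that one can, with almost polynomial savings over a linear scan. There are three parts to the answer:
\begin{itemize}
\item We define \emph{comparison sketches}. These only decide which of two dataset points may be the near neighbor. They exist for every norm with approximation $3+\eps$.
\item We convert any comparison sketch into vectors whose inner product is about $1$ for near pairs, and is polynomially small on average over far points.
\item We compute many inner products with a single query vector in far less time than it takes to read the vectors involved.
\end{itemize}

\subsection{Related Work}

\paragraph{Near Neighbors in $\ell_\infty$ and $\ell_p$.}
For $\rho\geq 2$, Indyk's trees~\cite{I01} have approximation $O(1+\log_{\rho}\log d)$ and size about $n^{\rho}$. By splitting the dataset into small groups, one obtains space $n^{1+\eps}$ and query time about $n^{1-\eps/\rho}$. The exponent is therefore $1-(\log d)^{-\Theta(1/c)}$ for a large constant approximation $c$, and it is $1-\Theta(1/\log d)$ for his $3$-approximation. The same splitting applied to~\cite{BBMWWZ24} gives exponent $1-\Theta(c/p)$ for $\ell_p$. See~\cite{KP26} for the regime of very fast queries, and~\cite{ACP08,KP12} for lower bounds against decision trees and data structures with few probes.

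The factor $3$ is a natural target. Any smaller approximation for $\ell_\infty$ solves the partial match problem~\cite{I01}, and the triangle inequality stops the usual hardness reductions at $3$~\cite{R18,KS20}.

\paragraph{Near Neighbors in General Norms.}
The $O(\log d)$-approximation of~\cite{ANNRW18a} uses nonlinear spectral gaps to partition the dataset. A time-efficient counterpart~\cite{ANNRW18b} has approximation $d^{o(1)}$. For constant approximation, the only earlier methods we know of have space or query time exponential in $d$, and so are useful only when $n$ is exponential in $d$.

\paragraph{Matrix-Vector Products.}
Tables save logarithmic factors in multiplying a preprocessed matrix by a vector~\cite{ADKF70}. For Boolean matrices, the online matrix-vector conjecture~\cite{HKNS15} asserts that no polynomial factor can be saved, and Larsen and Williams~\cite{LW17} save $2^{\Omega(\sqrt{\log n})}$. Alman and Vassilevska Williams~\cite{AV26} recently obtained polynomial savings when the vector comes from a list announced in advance. Our application needs integer products and has no such list.

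\subsection{Comparison Sketching}

Throughout, $P$ is the dataset and $Q\subset\R^d$ is the set of possible queries. Given $q\in Q$, a point $x\in P$ is \emph{near} if $\|x-q\|\le r$ and \emph{far} if $\|x-q\|>cr$. In the next definition, $W_q(x,y)$ should be read as the extent to which $x$ loses to $y$ as a candidate neighbor of $q$.

\begin{definition}[Comparison Sketches]\label{def:cs}
Let $R\ge d$ be an integer. A comparison sketch for $(P,Q)$ with scale $r$, approximation $c$, size $R$ and error $\eta$ consists of maps $a\colon P\times P\to[-R,R]^R$ and $b\colon Q\times P\to[-R,R]^R$, computable in time $R^{O(1)}$, such that
\[ W_q(x,y)=\langle a(x,y),\,b(q,y)\rangle \]
satisfies the following for every $q\in Q$:
\begin{itemize}
\item \emph{\textbf{Complementarity}}: $W_q(x,y)+W_q(y,x)=1$ for all $x,y\in P$.
\item \emph{\textbf{Near Beats Far}}: $|W_q(x,y)|\le\eta$ whenever $x$ is near and $y$ is far.
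\end{itemize}
\end{definition}

\paragraph{No Distances are Estimated.} When $x$ and $y$ are both far, the outcome of their comparison may be arbitrary. We only ask that the two outcomes add up to exactly $1$. This weak requirement is what allows small sketches for every norm.

\paragraph{Worst-Case Near, Average-Case Far.} From a comparison sketch we will derive a guarantee which holds for every near point, but only on average over the far points (Lemma~\ref{lem:isolate}). This is the same asymmetry as in average-distortion sketching~\cite{BBMWWZ24}. The difference is that our decoder is an inner product, so the sketches of many points may be added together.

\subsection{Our Contributions}

\paragraph{The $\ell_\infty$ and $\ell_p$ Norms.} Our first result removes $d$ and $p$ from the exponent of the query time. The problem and the model of computation are specified at the start of Section~\ref{sec:ann}.

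\begin{theorem}[Near Neighbors in $\ell_p$]\label{thm:lp}
For every $\eps\in(0,1]$ there is $\delta>0$ such that, for all $p\in[1,\infty]$, there is a data structure for $(3+\eps,r)$-approximate near neighbor in $\ell_p^d$ with the following guarantees:
\begin{itemize}
\item \emph{\textbf{Query Time}}: $O(d^2\cdot n^{1-\delta/\log\log n})$.
\item \emph{\textbf{Space and Preprocessing Time}}: $O(d\cdot n^{1+\eps})$.
\end{itemize}
For $p=\infty$, the approximation is $3$.
\end{theorem}

For example, let $d=2^{\sqrt{\log n}}$. Theorem~\ref{thm:lp} saves a factor of $2^{\Omega(\log n/\log\log n)}$. With the same space and any constant approximation, Indyk's trees save $2^{(\log n)^{1-\Omega(1)}}$. They match our query time only at approximation $\Omega(\log\log d/\log\log\log d)$. When $d$ is polylogarithmic in $n$, or $p$ is constant, Theorem~\ref{thm:lp} does not improve on the known exponents.

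\paragraph{All Norms.} We assume that a norm is given by a deterministic oracle which, on input $z$, returns $\|z\|$ and a linear functional $f$ of dual norm at most $1$ with $f(z)=\|z\|$. We charge $O(d)$ time per call. We also assume coordinates in which $\|z\|_\infty\le\|z\|\le d\|z\|_\infty$. Every norm has such coordinates by Auerbach's lemma, and a factor $d^{O(1)}$ would serve equally well.

\begin{theorem}[Near Neighbors in Every Norm]\label{thm:norm}
For every $\eps\in(0,1]$ there is $\delta>0$ such that, for every norm on $\R^d$ with $d\ge4$, there is a data structure for $(3+\eps,r)$-approximate near neighbor with the following guarantees:
\begin{itemize}
\item \emph{\textbf{Query Time}}: $O(d^2\cdot n^{1-\delta/(\log d\,\cdot\,\log\log d\,\cdot\,\log\log n)})$.
\item \emph{\textbf{Space and Preprocessing Time}}: $O(d\cdot n^{1+\eps})$.
\end{itemize}
\end{theorem}

For $d\ge\log n$ the exponent is $1-1/\polylog(d)$, and for $d=\polylog(n)$ it is $1-1/(\log\log n)^{2+o(1)}$. The savings exceed any fixed polynomial in $d$ already when $n=2^{\tilde O(\log^2 d)}$.

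\paragraph{Decoding Many Sketches.} Both theorems rely on the following data structure, which involves no geometry.

\begin{theorem}\label{thm:mv}
Let $D\ge16$ be an integer and let $\alpha\in[1/D,1]$. There is $Z=D^{O(\log(2/\alpha)\log\log D)}$ and a deterministic data structure which preprocesses a matrix $A\in[-D,D]^{n\times D}$ in time and space $nZ$. Given $v\in[-D,D]^D$, it outputs every entry of $Av$ to within $1/D$ in total time
\[ n\cdot D^{\alpha}\cdot(\log D)^{O(\log(2/\alpha))}+Z . \]
\end{theorem}

\paragraph{Open Problems.}
\begin{itemize}
\item \textbf{A Fixed Power of $n$.} We do not obtain query time $n^{1-\Omega(1)}$. The factor $\log\log n$ in Theorem~\ref{thm:lp} comes only from the factor $\log\log D$ in Theorem~\ref{thm:mv}. Removing it there would also refute the online matrix-vector conjecture. Can it be removed for near neighbors directly?
\item \textbf{General Norms.} Our comparison sketches have size $O(d\log n)$ for $\ell_\infty$, but $d^{O(\log(1/\eta))}$ for general norms. Does every norm have comparison sketches of size $(d\log n/\eta)^{O(1)}$ with constant approximation? If so, the query time of Theorem~\ref{thm:lp} would extend to all norms.
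\end{itemize}

\subsection{Technical Overview}

We describe the case of $\ell_\infty$, where the goal is to save a factor of roughly $G$ over a linear scan.

\textbf{A Tournament on the Dataset.} Two points at distance more than $2r$ are separated by a threshold in some coordinate. Declare the winner to be the point on the same side as $q$. Then a near point beats every point at distance more than $3r$ from $q$. This source of the factor $3$ is well known: it underlies the Scheff\'e tournament in density estimation~\cite{DL01} and the deciding coordinates of~\cite{WZ26}. Finding the winner by playing the matches, however, takes $n-1$ comparisons.

\textbf{Signed Weights Isolate the Winner.} Sample landmarks $y_1,\dots,y_m$ from the dataset and consider
\[ \kappa(x)=1-\sum_i w_i\,W_q(x,y_i), \]
where only far landmarks receive weight. A near point loses none of these matches, so it has $\kappa(x)=1$ \emph{whatever the weights are}. The query is thus free to choose signed weights which make $\kappa$ almost vanish on far points. Such weights exist because $W+W^{\top}$ is the all-ones matrix, the identity which also shows that tournament matrices have nearly full rank~\cite{dC91}. We find them by solving one regularized linear system, and use a leave-one-out argument in the style of ridge regression. Following~\cite{V15,CCF04}, we then add up $\kappa$ with random signs over groups of $G$ points. It remains to compute $n/G$ inner products in dimension $D=(dG)^{O(1)}$. Done directly, this is slower than a linear scan.

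\textbf{Hashing with Interference.} Suppose we want $Av$ for a vector $v\in\{0,1\}^D$. We assign a polynomial $F_e$ to each column $e$, and hash $v$ to $V=\sum_e v_eF_e$. The hash has only $O(\log D)$ coefficients, so it can be used as a table address. From the point of view of column $e$, the hash equals $v_eF_e$ plus interference from all other columns. We let the hash function vary, and view the table entries we read as values of a polynomial in the parameters of the hash function. The entries of $Av$ will be the coefficients of its \emph{typical} monomials, and all interference will land on atypical monomials. Since the latter are few, we read few table entries per output. This is reminiscent of interference alignment~\cite{CJ08}, and of the use of degree concentration in~\cite{CLP17}. Tables of polynomial values were used for a different purpose in~\cite{KU11}.

\textbf{Pushing the Interference Away.} A single interfering factor barely changes the degrees of a monomial. We therefore apply the majority polynomial to many coefficients of the hash. Because $v_e$ is $0$ or $1$, every error term then has interference in most of its factors, and its degrees are far from typical. For this to be useful, every typical monomial must be expressible through long products of the coefficients of $F_e$. We take $F_e$ to be a product of short generic polynomials, and the required expression is then supplied by the Dedekind--Mertens lemma.

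\section{From Comparisons to Inner Products}\label{sec:isolate}

In this section, we show that a comparison sketch makes near points stand out. Fix an integer $G\ge1$ and a comparison sketch of size $R$ and error $\eta\le1/(100G)$. We use the following parameters:
\begin{itemize}
\item \textbf{Bound on Comparisons}: $M=R^3$, so that $|W_q(x,y)|\le M$ always.
\item \textbf{Number of Landmarks}: $m=(288MG^2)^2$.
\item \textbf{Regularization}: $\lambda=M\sqrt m$.
\item \textbf{Dimension}: $D=mR+1=(RG)^{O(1)}$.
\end{itemize}

\begin{lemma}\label{lem:isolate}
The random maps $\bphi\colon P\to[-R,R]^D$ and $\bpsi\colon Q\to[-R,R]^D$ of Figure~\ref{fig:isolate} are computable in time $D^{O(1)}$, and satisfy the following for every $q\in Q$:
\begin{itemize}
\item \emph{\textbf{Near Points}}: Every near $x\in P$ has $|\langle\bphi(x),\bpsi(q)\rangle-1|\le1/8$, with probability $1$.
\item \emph{\textbf{Far Points}}: We have
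\[ \frac1n\sum_{x\in P\text{ far}}\Ex\left[\langle\bphi(x),\bpsi(q)\rangle^2\right]\le\frac1{64G^2}. \]
\end{itemize}
\end{lemma}

\begin{figure}[H]
\begin{framed}
\textbf{Inner Product Sketch.} Draw landmarks $\by_1,\dots,\by_m$ independently and uniformly from $P$.

\medskip
\textbf{Dataset Map.} For $x\in P$, let $\bphi(x)=\big(1,\,a(x,\by_1),\dots,a(x,\by_m)\big)$.

\medskip
\textbf{Query Map.} For $q\in Q$:
\begin{enumerate}
\item Let $S$ be the set of $i\in[m]$ for which $\by_i$ is far, and let $W_S=\big(W_q(\by_i,\by_j)\big)_{i,j\in S}$.
\item Let $(w_i)_{i\in S}=(\lambda I+W_S)^{-1}\one$, and let $w_i=0$ for $i\notin S$.
\item Output $\bpsi(q)=\big(1,\,-w_1b(q,\by_1),\dots,-w_mb(q,\by_m)\big)$.
\end{enumerate}
\end{framed}
\caption{The maps of Lemma~\ref{lem:isolate}.}\label{fig:isolate}
\end{figure}

Complementarity enters through the following claim, which also shows that the weights are well defined.

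\begin{claim}\label{cl:resolvent}
Let $W$ be a real square matrix with $W+W^\top=\one\one^\top$, and let $\lambda>0$. Then $\lambda I+W$ is invertible, its inverse has operator norm at most $1/\lambda$, and $w=(\lambda I+W)^{-1}\one$ satisfies $\|w\|_2^2\le1/(2\lambda)$.
\end{claim}

\begin{proof}
Every vector $u$ satisfies $\langle u,(\lambda I+W)u\rangle=\lambda\|u\|_2^2+\frac12\langle u,\one\rangle^2$. By Cauchy--Schwarz, $\|(\lambda I+W)u\|_2\ge\lambda\|u\|_2$, which gives the first two assertions. Taking $u=w$ gives $\lambda\|w\|_2^2=\langle w,\one\rangle-\frac12\langle w,\one\rangle^2\le\frac12$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:isolate}]
Fix $q$ and write
\[ \kappa(x)=\langle\bphi(x),\bpsi(q)\rangle=1-\sum_{i\in S}w_iW_q(x,\by_i). \]
By Claim~\ref{cl:resolvent}, every $|w_i|\le1$, so the entries of $\bpsi(q)$ lie in $[-R,R]$. Moreover, $\|w\|_1\le\sqrt{m/(2\lambda)}=12G$. If $x$ is near, then $|W_q(x,\by_i)|\le\eta$ for all $i\in S$, and hence $|\kappa(x)-1|\le12G\eta\le1/8$.

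For the far points, draw one more uniform point $\by_0\in P$. We must bound $\Ex[\kappa(\by_0)^2\cdot\one\{\by_0\text{ is far}\}]$. Let $(w_0^+,\dots,w_m^+)$ be the weights obtained by running Steps 1 and 2 on $\by_0,\dots,\by_m$, with the same $\lambda$. Permuting these $m+1$ points permutes the weights and does not change the distribution of the points. Hence, by Claim~\ref{cl:resolvent},
\begin{equation}\label{eq:exch}
\Ex\left[(w_0^+)^2\right]=\frac{\Ex\left[\|w^+\|_2^2\right]}{m+1}\le\frac1{2\lambda m}.
\end{equation}
Suppose $\by_0$ is far, and let $g=(W_q(\by_0,\by_i))_{i\in S}$ and $g'=(W_q(\by_i,\by_0))_{i\in S}$. Since $W_q(\by_0,\by_0)=1/2$, the system defining $w^+$ reads
\[ (\lambda+\tfrac12)\,w_0^++\langle g,w_S^+\rangle=1,\qquad w_0^+g'+(\lambda I+W_S)\,w_S^+=\one. \]
The second equation gives $w_S^+=w_S-w_0^+(\lambda I+W_S)^{-1}g'$. Substituting into the first,
\[ \kappa(\by_0)=1-\langle g,w_S\rangle=w_0^+\cdot\Big(\lambda+\tfrac12-\big\langle g,(\lambda I+W_S)^{-1}g'\big\rangle\Big). \]
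Both $g$ and $g'$ have Euclidean norm at most $M\sqrt m=\lambda$, so the expression in parentheses has absolute value at most $2\lambda+\frac12\le3\lambda$. Together with (\ref{eq:exch}),
\[ \Ex\left[\kappa(\by_0)^2\cdot\one\{\by_0\text{ is far}\}\right]\le\frac{9\lambda^2}{2\lambda m}=\frac{9M}{2\sqrt m}=\frac1{64G^2}.\qedhere \]
\end{proof}

\section{Decoding Many Sketches at Once}\label{sec:mv}

We now prove Theorem~\ref{thm:mv}, beginning with a reduction to Boolean vectors. Round the entries of $A$ and $v$ toward zero to multiples of $1/(2D^3)$. This changes each entry of $Av$ by at most $1/D$. Scale both to be integral, and write the positive and negative parts of each entry of $v$ in binary. Replace each column of $A$ by its multiples by the corresponding numbers $\pm2^i$. It now suffices to compute $Av$ exactly, where $v\in\{0,1\}^{D'}$ with $D'=O(D\log D)$, and $A$ has integer entries of magnitude $D^{O(1)}$. We set the following parameters:
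\begin{itemize}
\item \textbf{Number of Levels}: $\sfL=\lceil8\ln D'\rceil$. We index the columns by a set $E\subset\{0,1\}^{\sfL}$ of $D'$ strings with pairwise Hamming distance at least $\sfL/4$. A ball of radius $\sfL/4$ contains at most an $\exp(-\sfL/8)$ fraction of the cube, so $E$ can be chosen greedily.
\item \textbf{Block Size}: $\sfs$ is the least integer for which $4\exp(-\sfs/2592)\le1/2$ and $(1-4\exp(-\sfs/2592))^{\sfL}\ge D^{-\alpha}$. Since $\sfL=O(\log D)$, we have $\sfs=O(\log(2/\alpha))$, which is also $O(\log D)$.
\item \textbf{Length of the Hash}: $\sfK=\sfL(\sfs-1)+1$. Note that $\sfK\ge\max\{\sfs,\sfL\}$.
\item \textbf{Degree of the Majority}: $\sfk=16\sfK+1$.
\item \textbf{Modulus}: $\sfp$ is one of the first $O(\log D)$ primes larger than $36\sfK$, so $\sfp=\sfK^{O(1)}$. We compute $Av$ modulo each of these primes, and finish by Chinese remaindering.
\end{itemize}
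All polynomials below are over $\F_{\sfp}$. For each level $l\in[\sfL]$ and each $j\in\{0,1\}$, introduce a \emph{block} of $\sfs$ variables $X_{l,j,0},\dots,X_{l,j,\sfs-1}$. We write $X$ for the collection of all $2\sfs\sfL$ variables. With one further indeterminate $z$, define
\[ f_{l,j}(z)=\sum_{i=0}^{\sfs-1}X_{l,j,i}\,z^i\qquad\text{and}\qquad F_e(z)=\prod_{l=1}^{\sfL}f_{l,e_l}(z)=\sum_{\gamma=0}^{\sfK-1}F_{e,\gamma}(X)\,z^{\gamma}\quad\text{for }e\in E. \]
Every monomial of $F_{e,\gamma}$ consists of exactly one variable from each of the blocks $(l,e_l)$. The \emph{hash} of $v\in\{0,1\}^E$ is the vector of $\sfK$ polynomials
\[ V(X)=(V_0,\dots,V_{\sfK-1}),\qquad V_\gamma=\sum_{e\in E}v_eF_{e,\gamma}(X). \]

\begin{definition}
Let $\calP$ be the span of the monomials which have degree exactly $36\sfK$ in the $2\sfs$ variables of each level. Such a monomial is \emph{balanced} if its degree in every block lies in $[17\sfK,19\sfK]$. We let $N$ be the number of balanced monomials, and
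\[ T=\dim\calP=\sft^{\sfL},\qquad\text{where}\quad\sft=\binom{36\sfK+2\sfs-1}{2\sfs-1}=(\log D)^{O(\sfs)}. \]
\end{definition}

Each balanced monomial will carry one entry of $Av$, and we will pay one lookup for each dimension of $\calP$. The first lemma says that the two numbers are close.

\begin{lemma}\label{lem:balanced}
$N\ge D^{-\alpha}\cdot T$.
\end{lemma}

\begin{proof}
The levels of a uniformly random monomial of $\calP$ are independent. By the choice of $\sfs$, it suffices to show that one level is unbalanced with probability at most $4\exp(-\sfs/2592)$. Place $36\sfK$ stars and $2\sfs-1$ bars independently and uniformly in $[0,1]$. Their order encodes a uniformly random monomial of degree $36\sfK$ in $2\sfs$ variables. Its degree in the first block is the number of stars to the left of the median bar.

By Hoeffding's inequality, the median bar is within $1/72$ of $1/2$ except with probability $2\exp(-2(2\sfs-1)/72^2)\le2\exp(-\sfs/2592)$. Given such a position, the number of stars to its left has mean within $\sfK/2$ of $18\sfK$. It is within $\sfK/2$ of its mean except with probability $2\exp(-\sfK/72)\le2\exp(-\sfs/2592)$. When both events hold, both blocks have degree in $[17\sfK,19\sfK]$.
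\end{proof}

The second lemma is the heart of the section. It extracts any one bit of $v$ from the hash and places it on any balanced monomial, without disturbing the other balanced monomials.

\begin{lemma}\label{lem:identity}
For every balanced monomial $\xi$ and every $e\in E$, there is a polynomial $H_{\xi,e}(X,Y)$, where $Y=(Y_0,\dots,Y_{\sfK-1})$, such that for all $v\in\{0,1\}^E$,
\[ H_{\xi,e}(X,V(X))=v_e\cdot\xi+(\text{a linear combination of unbalanced monomials of }\calP). \]
It can be constructed, and evaluated at any point, in time $\sfK^{O(\sfK)}$.
\end{lemma}

\begin{figure}[H]
\begin{framed}
\textbf{Multiplying $N$ Rows Modulo $\sfp$.} Index the rows of $A$ by the balanced monomials. Fix a set $U\subset\F_{\sfp}^{2\sfs}$ of $\sft$ points such that a homogeneous polynomial of degree $36\sfK$ in $2\sfs$ variables is determined by its values on $U$.

\medskip
\textbf{Preprocessing.} Let $H=\sum_{\xi,e}A_{\xi,e}H_{\xi,e}$. \emph{Store} $H(\omega,y)$ for all $\omega\in U^{\sfL}$ and all $y\in\F_{\sfp}^{\sfK}$.

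\medskip
\textbf{Query.} Given $v\in\{0,1\}^E$:
\begin{enumerate}
\item Compute $V(\omega)\in\F_{\sfp}^{\sfK}$ for every $\omega\in U^{\sfL}$.
\item Look up the $T$ values $H(\omega,V(\omega))$.
\item Interpolate the polynomial in $\calP$ with these values, and output its coefficients on the balanced monomials.
\end{enumerate}
\end{framed}
\caption{The data structure of Theorem~\ref{thm:mv}, for one prime and one batch of rows.}\label{fig:mv}
\end{figure}

\begin{proof}[Proof of Theorem~\ref{thm:mv} assuming Lemma~\ref{lem:identity}]
Split the rows into $\lceil n/N\rceil$ batches of $N$ rows, padding with zeros, and apply Figure~\ref{fig:mv} to each batch and each prime. Since $\sfp>36\sfK$, a polynomial of degree $36\sfK$ is determined by its values on $\F_{\sfp}^{2\sfs}$, so Gaussian elimination finds a suitable set $U$. Evaluation of $\calP$ on $U^{\sfL}$ is then the $\sfL$-th Kronecker power of an invertible $\sft\times\sft$ matrix. By Lemma~\ref{lem:identity}, the polynomial $H(X,V(X))$ lies in $\calP$, and its coefficient on a balanced monomial $\xi$ is $\sum_eA_{\xi,e}v_e$. Thus, the output is correct.

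The quantities $T$, $\sfp^{\sfK}$ and $2^{\sfL}$ are all at most $\sfK^{O(\sfK)}=D^{O(\sfs\log\log D)}$. For a suitable $Z$ of this form, preprocessing a batch for all primes takes time at most $Z$. Step 1 of the query is shared by all batches and takes time at most $Z/2$. Step 3 applies the inverse of the Kronecker power one level at a time, using $O(T\cdot\sfL\sft)$ operations. By Lemma~\ref{lem:balanced}, Steps 2 and 3 over all batches and primes take time
\[ O(\log D)\cdot\left(\frac nN+1\right)\cdot T\cdot\sfL\sft\le n\cdot D^\alpha\cdot(\log D)^{O(\sfs)}+Z/2 . \]
Chinese remaindering adds $\polylog(D)$ time per row.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:identity}}

For a polynomial $f$ in $z$ with coefficients in a commutative ring, let $\fc(f)$ be the ideal generated by its coefficients. We use one classical fact.

\begin{fact}[Dedekind--Mertens lemma, see~\cite{HH98}]\label{fact:dm}
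If $f$ and $g$ are polynomials in $z$ over a commutative ring, and $g$ has degree at most $j$, then $\fc(f)^{j+1}\,\fc(g)=\fc(f)^{j}\,\fc(fg)$.
\end{fact}

Fix $\xi$ and $e$. We first write $\xi$ in terms of long products of the coefficients of $F_e$. Below, $\vec\gamma=(\gamma_1,\dots,\gamma_{\sfk})$ ranges over $\{0,\dots,\sfK-1\}^{\sfk}$.

\begin{claim}\label{cl:factor}
There are polynomials $\xi_{\vec\gamma}(X)$ such that
\begin{equation}\label{eq:factor}
\xi=\sum_{\vec\gamma}\xi_{\vec\gamma}\cdot\prod_{i=1}^{\sfk}F_{e,\gamma_i}.
\end{equation}
Moreover, every monomial of $\xi_{\vec\gamma}$ has degree $\sfk$ less than $\xi$ in each block $(l,e_l)$, and the same degree as $\xi$ in every other block.
\end{claim}

\begin{proof}
We work in the ring $\F_{\sfp}[X]$. Let $\fm_l=\fc(f_{l,e_l})$, which is the ideal generated by the block $(l,e_l)$. Let $\fc_l=\fc(f_{1,e_1}\cdots f_{l,e_l})$, where $\fc_0$ is the unit ideal. All partial products have degree at most $\sfK-1$ in $z$, so Fact~\ref{fact:dm} gives
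\[ \fm_l^{\sfK}\,\fc_{l-1}=\fm_l^{\sfK-1}\,\fc_l\qquad\text{for every }l\in[\sfL]. \]
Let $\fm=\fm_1\cdots\fm_{\sfL}$. Applying these identities for $l=1,\dots,\sfL$ in turn yields $\fm^{\sfK}=\fm^{\sfK-1}\,\fc(F_e)$. Applying this $\sfk$ times,
\[ \fm^{17\sfK}=\fm^{\sfK-1+\sfk}=\fm^{\sfK-1}\,\fc(F_e)^{\sfk}\subset\fc(F_e)^{\sfk}. \]
A balanced monomial has degree at least $17\sfK$ in every block, so $\xi\in\fm^{17\sfK}$, and (\ref{eq:factor}) follows. Each product in (\ref{eq:factor}) is homogeneous of degree $\sfk$ in each block $(l,e_l)$ and involves no other variables. We may therefore discard all monomials of $\xi_{\vec\gamma}$ which do not have the stated degrees.
\end{proof}

Next, we replace each product in (\ref{eq:factor}) by a homogeneous version of the majority polynomial:
\[ \mathrm{Maj}_{\vec\gamma}(X,Y)=\sum_{\substack{I\subset[\sfk]\\|I|>\sfk/2}}\ \prod_{i\in I}Y_{\gamma_i}\prod_{i\notin I}(F_{e,\gamma_i}-Y_{\gamma_i}),\qquad H_{\xi,e}=\sum_{\vec\gamma}\xi_{\vec\gamma}\cdot\mathrm{Maj}_{\vec\gamma}. \]
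For $e^1,\dots,e^{\sfk}\in E$, call the product $\prod_{i=1}^{\sfk}F_{e^i,\gamma_i}$ \emph{corrupted} if $e^i\ne e$ for more than $\sfk/2$ indices $i$.

\begin{claim}\label{cl:flat}
For every $v\in\{0,1\}^E$, the difference $\mathrm{Maj}_{\vec\gamma}(X,V(X))-v_e\prod_iF_{e,\gamma_i}$ is a linear combination of corrupted products.
\end{claim}

\begin{proof}
Write $V_\gamma=v_eF_{e,\gamma}+J_\gamma$, where $J_\gamma=\sum_{e'\ne e}v_{e'}F_{e',\gamma}$. Suppose $v_e=0$. The term of $\mathrm{Maj}_{\vec\gamma}$ indexed by $I$ then has the factor $J_{\gamma_i}$ for each $i\in I$. Since $|I|>\sfk/2$, this term expands into corrupted products.

Suppose $v_e=1$. The sum of the same terms over \emph{all} $I\subset[\sfk]$ equals $\prod_iF_{e,\gamma_i}$. Since $\sfk$ is odd, the difference in the claim is the negative of the sum over $|I|<\sfk/2$. Each of these terms has the factor $F_{e,\gamma_i}-V_{\gamma_i}=-J_{\gamma_i}$ for each $i\notin I$, so it also expands into corrupted products.
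\end{proof}

\begin{claim}\label{cl:junk}
If $\prod_iF_{e^i,\gamma_i}$ is corrupted, then every monomial of $\xi_{\vec\gamma}\cdot\prod_iF_{e^i,\gamma_i}$ lies in $\calP$ and is unbalanced.
\end{claim}

\begin{proof}
Each $F_{e^i,\gamma_i}$ has degree $1$ in every level, so the monomial has degree $36\sfK$ in every level. Let $\Delta_l$ be the number of indices $i$ with $e^i_l\ne e_l$. By Claim~\ref{cl:factor}, the degree of the monomial in block $(l,e_l)$ is $\Delta_l$ less than that of $\xi$. More than $\sfk/2$ of the strings $e^i$ differ from $e$, each in at least $\sfL/4$ positions. Hence $\sum_l\Delta_l>\sfk\sfL/8$, and some level has $\Delta_l>\sfk/8>2\sfK$. For this $l$, the degree in block $(l,e_l)$ is less than $19\sfK-2\sfK=17\sfK$.
\end{proof}

The three claims give the identity in Lemma~\ref{lem:identity}. The coefficients of the polynomials $\xi_{\vec\gamma}$ are found by solving (\ref{eq:factor}), which is a linear system with $\sfK^{O(\sfK)}$ unknowns and equations. The formula for $H_{\xi,e}$ then has $\sfK^{O(\sfK)}$ terms. This completes the proof. \qed

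\section{Application to Near Neighbor Search}\label{sec:ann}

\begin{definition}[$(c,r)$-Approximate Near Neighbor]
The task is to preprocess a set $P$ of $n$ points so that, for each fixed query $q$ with some point of $P$ within distance $r$, the data structure returns a point of $P$ within distance $cr$ of $q$ with probability at least $2/3$.
\end{definition}

\begin{remark}[Model of Computation]
Arithmetic on coordinates takes unit time, and computing a distance takes time $O(d)$. In our applications, the tables of Section~\ref{sec:mv} and all operations on them involve only $O(\log n)$-bit integers. For points in $[\Delta]^d$, trying $O(\log(d\Delta)/\eps)$ values of $r$ gives approximate \emph{nearest} neighbors, at the cost of a further factor $1+\eps$ in the approximation.
\end{remark}

We first combine Lemma~\ref{lem:isolate} and Theorem~\ref{thm:mv} into a data structure which reports near points. Its running time depends on the number of points which are not far, which will be useful for $\ell_p$.

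\begin{lemma}\label{lem:report}
Let $G\ge\log_2(2n)$ be an integer, and suppose $(P,Q)$ has a comparison sketch with scale $r$, approximation $c$, size $R$ and error at most $1/(100G)$. Let $D=(RG)^{O(1)}$ be as in Section~\ref{sec:isolate}, and let $\alpha\in[1/D,1]$. There are
\[ Z=D^{O(\log(2/\alpha)\log\log D)}\qquad\text{and}\qquad\Gamma=D^\alpha\cdot(\log D)^{O(\log(2/\alpha))}\cdot\log(2n) \]
such that the data structure of Figure~\ref{fig:ann} uses $nZ$ space and preprocessing time, and satisfies the following for each $q\in Q$:
\begin{itemize}
\item \emph{\textbf{Success Probability}}: Each near point is reported with probability at least $1/24$.
\item \emph{\textbf{Query Time}}: The expected time is $O(d\,\Gamma\cdot(n/G+\nu)+Z)$, where $\nu$ is the number of points of $P$ within distance $cr$ of $q$.
\end{itemize}
\end{lemma}

\begin{figure}[H]
\begin{framed}
\textsc{Preprocess}$(P)$. Draw $(\bphi,\bpsi)$ from Lemma~\ref{lem:isolate}. Give the points distinct names $\mathrm{id}(x)\in\{0,1\}^{\ell}$, where $\ell=\lceil\log_2(2n)\rceil\le G$. Let $B_0=\lceil n/G\rceil$. For each $B\in\{B_0,2B_0,4B_0,\dots\}$ with $B<8n$:
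\begin{enumerate}
\item Give each $x\in P$ an independent uniform bucket $\bh(x)\in[B]$ and sign $\bsigma(x)\in\{-1,1\}$.
\item Form the matrix $A_B$ whose row $(j,i)\in[B]\times[\ell]$ is
\[ \sum_{x\,:\,\bh(x)=j}\bsigma(x)\cdot\mathrm{id}(x)_i\cdot\bphi(x). \]
If bucket $j$ has more than $8G+1$ points, use zero rows for it instead.
\item Preprocess $A_B$ using Theorem~\ref{thm:mv}.
\end{enumerate}

\textsc{Query}$(q)$. Compute $\bpsi(q)$. For each $B$ as above:
\begin{enumerate}
\item If $B>B_0$, sample $\lceil n/B\rceil$ independent uniform points of $P$, and skip this $B$ if all are far.
\item Compute $A_B\,\bpsi(q)$ using Theorem~\ref{thm:mv}.
\item For each $j\in[B]$, form the name whose $i$-th bit is $1$ exactly when entry $(j,i)$ has absolute value more than $1/2$. If it names a near point, report that point.
\end{enumerate}
\end{framed}
\caption{Reporting near points.}\label{fig:ann}
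\end{figure}

\begin{proof}
The entries of $A_B$ and $\bpsi(q)$ have magnitude at most $(8G+1)R\le D$, so Theorem~\ref{thm:mv} applies. There are $O(n\ell)$ rows in total. Since $d,\ell\le D$, the bound on preprocessing follows after increasing the constant in $Z$.

\emph{Query Time.} There are $O(\log(2G))$ values of $B$. Computing $\bpsi(q)$ and running Step 1 for all of them takes time $D^{O(1)}$. Steps 2 and 3 take time $O(Bd+B\ell\cdot D^{\alpha}(\log D)^{O(\log(2/\alpha))})$, in addition to the additive term of Theorem~\ref{thm:mv}. For $B>B_0$, they are executed with probability at most $\lceil n/B\rceil\cdot\nu/n\le9\nu/B$. Summing over $B$ gives the claimed bound.

\emph{Success Probability.} Fix a near point $x^*$, and consider the smallest $B$ in our list with $B\ge4\nu$. Either $B=B_0$, or $B<8\nu$. In both cases, Step 1 lets this $B$ through with probability at least $1-\exp(-1/8)\ge1/9$, independently of the preprocessing. We bound the probabilities of three bad events for the bucket of $x^*$:
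\begin{itemize}
\item[(i)] It contains another point which is not far. This has probability at most $\nu/B\le1/4$.
\item[(ii)] It contains more than $8G$ other points. The expected number of other points is at most $n/B\le G$, so this has probability at most $1/8$.
\item[(iii)] For some $i\in[\ell]$, the sum of $\bsigma(x)\cdot\mathrm{id}(x)_i\cdot\langle\bphi(x),\bpsi(q)\rangle$ over the far points $x$ in the bucket has absolute value more than $1/4$. The signs are independent, so by Lemma~\ref{lem:isolate} each such sum has second moment at most $(n/B)/(64G^2)\le1/(64G)$. By Chebyshev's inequality and a union bound over $\ell\le G$ indices, this has probability at most $1/4$.
\end{itemize}
With probability at least $3/8$, none of these occurs. The computed entry $(\bh(x^*),i)$ is then within $1/8+1/4+1/D<1/2$ of $\bsigma(x^*)\cdot\mathrm{id}(x^*)_i$ for every $i$, and $x^*$ is reported. The overall probability is at least $(1/9)(3/8)=1/24$.
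\end{proof}

\begin{corollary}\label{cor:ann}
In the setting of Lemma~\ref{lem:report}, there is a data structure for $(c,r)$-approximate near neighbor with queries in $Q$ which succeeds with probability at least $0.9$. It uses $O(nZ)$ space and preprocessing time, and has worst-case query time $O(d\,\Gamma\cdot n/G+Z)$.
\end{corollary}

\begin{proof}
First check $3G$ random points of $P$. If $\nu\ge n/G$, one of them is a valid answer with probability at least $1-\exp(-3)>0.9$. Then query $100$ independent copies of Lemma~\ref{lem:report}, and stop after $20$ times the bound on their expected total time for $\nu=n/G$. If $\nu<n/G$, this fails with probability at most $(23/24)^{100}+1/20<0.1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lp}}

For $\ell_\infty$, the one point requiring care is that comparisons against a fixed $y$ should use only a few thresholds.

\begin{lemma}\label{lem:linf}
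For any $n$ points $P\subset\ell_\infty^d$ and any $r>0$, the pair $(P,\R^d)$ has a comparison sketch with scale $r$, approximation $3$, size $O(d\log(2n))$ and error $0$. It is constructed in time $O(dn\log(2n))$.
\end{lemma}

\begin{proof}
For each $j\in[d]$, store the set $\{x_j+r:x\in P\}$ in a balanced binary search tree. A search for a real number moves left at nodes which are at least that number, and right at all other nodes. The two \emph{sides} of a threshold $\theta$ are $(-\infty,\theta]$ and $(\theta,\infty)$.

If $\|x-y\|_\infty\le2r$, set $W_q(x,y)=1/2$. Otherwise, let $j$ be the first coordinate with $|x_j-y_j|>2r$, and consider the interval
\[ \big[\min\{x_j,y_j\}+r,\ \max\{x_j,y_j\}-r\big). \]
It contains a node of the $j$-th tree, namely its left endpoint. Let $\theta$ be the node in the interval closest to the root. This node is unique, since the lowest common ancestor of two nodes in an interval lies in that interval. Set $W_q(x,y)=1$ if $q_j$ is on the same side of $\theta$ as $y_j$, and $W_q(x,y)=0$ otherwise.

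The choice of $(j,\theta)$ is symmetric in $x$ and $y$, and the intervals $[x_j-r,x_j+r]$ and $[y_j-r,y_j+r]$ lie on opposite sides of $\theta$. This gives complementarity. If $x$ is near and $y$ is far, then $\|x-y\|_\infty>2r$ and $q_j\in[x_j-r,x_j+r]$, so $W_q(x,y)=0$.

All proper ancestors of $\theta$ lie outside the interval, so the searches for both of its endpoints pass through $\theta$. One of these endpoints is $y_j-r$ or $y_j+r$. Thus, for fixed $y$, the pair $(j,\theta)$ comes from a list of $O(d\log(2n))$ pairs which does not depend on $x$. Let $b(q,y)$ consist of the constant $1/2$ and the outcome of the test for each pair in this list. Let $a(x,y)$ be the standard basis vector which selects the appropriate entry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
Let $\beta=\eps/3$ and $G=\lceil n^{\delta_0/\log\log n}\rceil$, where $\delta_0>0$ depends only on $\eps$. If $n$ is below a constant depending on $\eps$, or if $d>G$, a linear scan meets the claimed bound. Otherwise, Lemma~\ref{lem:linf} gives $D=G^{O(1)}$ in Lemma~\ref{lem:report}. Choose a constant $\alpha$ so that $\Gamma\le G^{\beta/4}$ for large $n$. Then $\log Z=O(\log G\cdot\log\log n)$, so a small enough $\delta_0$ ensures $GZ\le n^{\eps/2}$. The case $p=\infty$ now follows from Corollary~\ref{cor:ann}.

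For $p<\infty$, rescale so that $r=1$. We use the standard embedding by exponential random variables, as in~\cite{ANNRW17,BBMWWZ24}. Draw independent $\bu_1,\dots,\bu_d\sim\mathrm{Exp}(1)$ and let $\Phi(x)_i=x_i/\bu_i^{1/p}$. For every $x\in\R^d$ and $\tau>0$,
\[ \Pr\left[\|\Phi(x)\|_\infty\le\tau\right]=\exp\left(-\|x\|_p^p/\tau^p\right). \]
Set $\tau^p=(1+\beta)/\ln G$. A point within $\ell_p$-distance $1$ of $q$ is mapped to within $\tau$ of $\Phi(q)$ with probability at least $G^{-1/(1+\beta)}$. A point at $\ell_p$-distance more than $3+\eps=3(1+\beta)$ is mapped to within $3\tau$ with probability at most $G^{-(1+\beta)^{p-1}}\le1/G$.

Draw $\lceil100\,G^{1/(1+\beta)}\rceil$ independent embeddings, and for each one build the data structure of Lemma~\ref{lem:report} on the image of $P$ in $\ell_\infty^d$ at scale $\tau$. This takes $O(nGZ)$ time and space. A query first checks $3G$ random points of $P$. This succeeds with probability $0.9$ if at least $n/G$ points lie within $\ell_p$-distance $3+\eps$ of $q$, so suppose there are fewer. The query then runs all the data structures, and checks the $\ell_p$-distance of each reported point. A fixed near point is missed by all of them with probability at most $\exp(-100/24)<0.02$. For each embedding, the expectation of $\nu$ is at most $2n/G$. Since $\beta/(1+\beta)\ge3\beta/4$, the expected total time is
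\[ O\left(G^{1/(1+\beta)}\cdot\left(d\cdot G^{\beta/4}\cdot n/G+Z\right)\right)=O\left(d\cdot n/G^{\beta/2}\right). \]
Stopping after $20$ times this bound adds at most $1/20$ to the failure probability.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:norm}}

In a general norm, different pairs may need unrelated separating hyperplanes. We therefore replace the threshold test by a low-degree polynomial in $q$.

\begin{lemma}\label{lem:general}
Let $d\ge4$, let $\|\cdot\|$ be a norm with $\|z\|_\infty\le\|z\|\le d\|z\|_\infty$, and let $P\subset Q=[0,10d]^d$. For $\eps\in(0,1]$ and $\eta\in(0,1/2]$, the pair $(P,Q)$ has a comparison sketch with scale $1$, approximation $3+\eps$, error $\eta$ and size $d^{O(\log(1/\eta)/\eps^2)}$.
\end{lemma}

\begin{proof}
If $x$ precedes $y$ in lexicographic order, let $f_{x,y}$ be the functional returned by the oracle on $y-x$, and let $f_{y,x}=-f_{x,y}$. Let $f_{x,x}=0$. In all cases, $f_{x,y}(y-x)=\|y-x\|$. Let $k$ be the least odd integer with $k\ge72\ln(1/\eta)/\eps^2$, and define
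\[ t_{x,y}(q)=\frac12+\frac{f_{x,y}(2q-x-y)}{4\max\{\|x-y\|,1\}},\qquad W_q(x,y)=\sum_{i>k/2}\binom ki\,t_{x,y}(q)^i\,\big(1-t_{x,y}(q)\big)^{k-i}. \]
We have $t_{y,x}=1-t_{x,y}$, so complementarity follows from the binomial theorem.

Suppose $x$ is near and $y$ is far. Then $\|x-y\|>2+\eps$, and
\[ f_{x,y}(2q-x-y)=2f_{x,y}(q-x)-\|x-y\|,\qquad\text{where }|f_{x,y}(q-x)|\le1. \]
Hence $f_{x,y}(2q-x-y)/\|x-y\|\in[-2,-\eps/3]$, which means $t_{x,y}(q)\in[0,1/2-\eps/12]$. So $W_q(x,y)$ is the probability that more than half of $k$ coins with this bias land heads. By Hoeffding's inequality, it is at most $\exp(-k\eps^2/72)\le\eta$.

Finally, $t_{x,y}$ is an affine function of $q$ whose coefficients have total magnitude $O(d^2)$. Thus $W_q(x,y)$ is a polynomial of degree at most $k$ in $q$, with coefficients of magnitude $d^{O(k)}$. Let $a(x,y)$ be its vector of coefficients, and let $b(q,y)$ be the vector of all monomials of degree at most $k$ in $q$. There are at most $(d+1)^k$ monomials, each of magnitude at most $(10d)^k$.
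\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Rescale so that $r=1$. For a small $\delta_0>0$ depending on $\eps$, let
\[ G=\left\lceil n^{\delta_0/(\log d\,\cdot\,\log\log d\,\cdot\,\log\log n)}\right\rceil . \]
As before, we use a linear scan if $n$ is bounded or $d>G$. We may therefore assume $\log d=O(\sqrt{\log n})$, which implies $\log G\ge(\log n)^{1/2-o(1)}$. In particular, $G\ge\log_2(2n)$.

Impose a randomly shifted grid of side $10d$. A near point $x^*$ has $\|x^*-q\|_1\le d$, so it shares a cell with $q$ with probability at least $0.9$. For each non-empty cell, translate its points into $[0,10d]^d$, and apply Corollary~\ref{cor:ann} with the sketch of Lemma~\ref{lem:general} and $\eta=1/(100G)$. A query locates its cell by binary search and uses only that cell's data structure. It succeeds with probability at least $0.8$.

It remains to bound the costs, with constants depending on $\eps$. The sketch has size $R=G^{O(\log d)}$, so $D=G^{O(\log d)}$, which is at most $n$ for small $\delta_0$. Choose $\alpha=\Theta(1/\log d)$ so that $D^\alpha\le G^{1/4}$. For large $n$ and small enough $\delta_0$,
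\[ \Gamma\le G^{1/4}\cdot2^{O((\log\log n)^2)}\le G^{1/2},\qquad\log Z=O(\log G\cdot\log d\cdot\log\log d\cdot\log\log n)\le\frac\eps2\log n. \]
The cells partition $P$, so the total space and preprocessing time are $O(dn^{1+\eps})$. The query time is $O(dn/G^{1/2}+n^{\eps/2})$, as required.
\end{proof}

\end{document}
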